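\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Co}{Coker}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
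\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\title{\textbf{Cohen--Macaulay modules of small rank over complete intersections}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove that a maximal Cohen--Macaulay module of rank $r$ over a complete
intersection is free if it is free in codimension $2r+1$ and $r!$ is invertible.
In particular, in characteristic different from two, all rank two ACM bundles
split on every smooth complete intersection of dimension at least five.
\end{abstract}

\section*{Introduction}

Let $R=Q/(f_1,\ldots,f_c)$ be a complete intersection, where $Q$ is a regular
local ring and $f_1,\ldots,f_c$ is a regular sequence. Grothendieck \cite{Gr}
proved that $R$ is factorial if it is regular in codimension $3$. Such a ring
therefore has no non--free maximal Cohen--Macaulay (briefly MCM) module of rank
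one. We study the same question in higher rank: does regularity in sufficiently
high codimension force the MCM modules of a given rank to be free? In the graded
case one asks whether the arithmetically Cohen--Macaulay (briefly ACM) bundles of
a given rank split on all smooth complete intersections $X\subset\PP^N$ of large
dimension.

For hypersurfaces the answer has long been known. H.~Kleppe \cite{Kl} showed that
rank two ACM bundles split when $\dim X\geq5$. Bruns \cite{Br} showed that the
non--free locus of a non--free MCM module of rank $r$ has codimension at most
$2r+1$. Tripathi \cite{Tr} improved this for bundles of rank three, and
Buchweitz, Greuel and Schreyer \cite{BGS} conjectured that the rank is at least
exponential in the dimension. Mohan Kumar, Rao and Ravindra \cite{KRR} proved
the splitting in rank two on general hypersurfaces of degree at least three
in $\PP^5$. All this work uses the two--periodic resolutions of
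Eisenbud \cite{Ei}.

If $c\geq2$, the resolutions are in general not periodic and much less is known.
Biswas and Ravindra \cite{BR} proved the splitting in rank two when $X$ has
dimension at least four, is \emph{general} and has \emph{sufficiently high
multidegree}. Lopez and Raychaudhury \cite{LR} excluded \emph{Ulrich} bundles of
rank at most three when $\dim X\geq 5$. The recent bounds in \cite{LRT},
\cite{U1} and \cite{U2} also concern Ulrich bundles. As far as we know, no
splitting theorem valid for all ACM bundles on all smooth complete intersections
of large dimension was available, even in rank two.

In this paper we show that Bruns' bound holds over every complete intersection,
whatever its codimension and its equations, provided that $r!$ is invertible
(see Theorem \ref{main}). Thus ACM bundles of rank $r$ split when
$\dim X\geq 2r+1$. In fact it is enough that the first $2r-1$ intermediate
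cohomology modules vanish, and $X$ need not be smooth (see Corollary
\ref{split}). We also treat the limit case $\dim X=2r$ over $\CC$. Here an ACM
bundle of rank $r$ splits if and only if its top Chern class is a multiple of the
$r$--th power of the hyperplane class (see Theorem \ref{chern}). For $r\geq 2$ it
always splits when $X$ is very general and is neither a quadric nor an
intersection of two quadrics (see Theorem \ref{general}). In rank two these
results are optimal for every multidegree (see Theorem \ref{ranktwo}). They imply
that a Gorenstein ideal of codimension $2$ in a complete intersection which is
regular in codimension $5$ has two generators, if $2$ is invertible
(see Corollary \ref{ideals}).

The rank two case is related to the paper of Baciu, Ene, Pfister and Popescu \cite{BEPP}.
Its Section 2 describes the orientable rank two MCM modules over the Fermat cubic
by skew symmetric matrix factorizations. For $c\geq2$ there is no such square
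matrix, but the skew symmetry survives as an alternating form on the punctured
spectrum. The Eisenbud operators, which take the place of periodicity, are
skew adjoint for this form. Their squares are then scalars, and these scalars lie
in a local cohomology module of $R$ which vanishes. In rank $r$ we replace the
alternating form by the alternating sum over the permutations of $r+1$ tensor
factors. This way of deriving the Cayley--Hamilton identity is classical
(see \cite{Pr}), and its use for proving nilpotency in tensor categories comes
from Kimura \cite{Ki} and Andr\'e and Kahn \cite{AK}. For hypersurfaces the class
of the Eisenbud operator on $X$ plays a central role in \cite{KRR}. Traces of
powers of Atiyah classes are studied by Buchweitz and Flenner \cite{BF}.

We do not expect the bound $2r+1$ to be sharp for $r\geq3$, and our argument
says nothing when the residue characteristic is positive and at most $r$.

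\section{Preliminaries}

Let $R=Q/(f_1,\ldots,f_c)$ be as above, with maximal ideal $\fm$ and residue
field $K$. Set $U=\Spec R\setminus\{\fm\}$. All modules are finitely generated.
Every localization of $R$ is again a quotient of a regular local ring by a
regular sequence.

First we recall the Eisenbud operators. Let $(F,\partial)$ be a minimal free
resolution of an $R$--module $M$. Lift the matrices of $\partial$ to matrices
$\tilde\partial$ over $Q$. Then we may write
\begin{equation}\label{eis}
\tilde\partial^{\,2}=\sum_{j=1}^c f_j\tilde t_j .
\end{equation}
The reductions $t_j$ of the $\tilde t_j$ are endomorphisms of the complex $F$
which lower the degree by two. They commute up to homotopy \cite[\S1]{Ei}. We
denote their classes by
$$\chi_1,\ldots,\chi_c\in\Ext^2_R(M,M).$$

\begin{thm}[\cite{Gu}, see also Section 9.1 in \cite{Av}]\label{gul}
Composition with $\chi_1,\ldots,\chi_c$ makes $\Ext^*_R(M,K)$ a finitely
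generated module over the polynomial ring in $c$ variables over $K$.
\end{thm}

\begin{cor}\label{nilp}
If all the $\chi_j$ are nilpotent in the Yoneda algebra $\Ext_R^*(M,M)$, then $M$
has finite projective dimension.
\end{cor}

\begin{proof}
By Theorem \ref{gul}, the vector space $\Ext^*_R(M,K)$ is finite dimensional.
\end{proof}

Suppose now that the restriction $\cE$ of $M$ to $U$ is locally free. Restriction
gives a homomorphism of graded algebras
$$\rho:\Ext^*_R(M,M)\longrightarrow\Ext^*_U(\cE,\cE)=H^*(U,\End\,\cE).$$

\begin{lem}\label{inj}
The map $\rho$ is injective in degrees $i<\depth M$. Moreover,
$H^i(U,\cO_U)=0$ for $1\leq i\leq\dim R-2$.
\end{lem}

\begin{proof}
Apply $\Hom(M,-)$, in the derived category of $R$, to the exact triangle
$$\mathbf{R}\Gamma_\fm(M)\longrightarrow M\longrightarrow
\mathbf{R}\Gamma(U,\cE)\longrightarrow\mathbf{R}\Gamma_\fm(M)[1].$$
By adjunction, $\Hom(M,\mathbf{R}\Gamma(U,\cE)[i])=\Ext^i_U(\cE,\cE)$. So the
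kernel of $\rho$ in degree $i$ is a quotient of
$\Hom(M,\mathbf{R}\Gamma_\fm(M)[i])$. This group is zero for $i<\depth M$,
because $\mathbf{R}\Gamma_\fm(M)$ has no cohomology in degrees below $\depth M$.
The second statement holds since $H^i(U,\cO_U)=H^{i+1}_\fm(R)$ for $i\geq1$ and
$R$ is Cohen--Macaulay.
\end{proof}

We say that $M$ satisfies $(S_k)$ if
$\depth M_\fp\geq\min\{k,\hgt\fp\}$ for all primes $\fp$. Over a Gorenstein ring
such a module is a $k$--th syzygy \cite[Theorem 3.8]{EG}. The following result
will be needed only for modules which are not MCM.

\begin{thm}[Evans and Griffith, see (9.5.6) in \cite{BH}]\label{eg}
Over a Noetherian local ring containing a field, a non--free $k$--th syzygy of
finite projective dimension has rank at least $k$.
\end{thm}

Finally we fix the notation in the graded case. Let $S=K[x_0,\ldots,x_N]$, let
$f_1,\ldots,f_c$ be a regular sequence of forms of degrees
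$d_1,\ldots,d_c\geq2$, and set $R=S/(f_1,\ldots,f_c)$. The scheme
$X=\mathrm{Proj}\,R$ has dimension $n=N-c$, which we assume to be at least $2$.
For a vector bundle $E$ on $X$ put
$$H^i_*(E)=\bigoplus_{k\in\mathbb{Z}}H^i(X,E(k)),\qquad M=H^0_*(E).$$
Then $\depth M\geq2$ and $H^{i+1}_\fm(M)=H^i_*(E)$ for $i\geq1$. The bundle $E$
is ACM if $H^i_*(E)=0$ for $0<i<n$, that is, if $M$ is MCM. It \emph{splits} if
it is a direct sum of bundles $\cO_X(k)$, that is, if $M$ is free.

Corollary \ref{nilp} and Lemma \ref{inj} hold in the graded case too. Here $U$ is
the punctured affine cone, $\cE$ is the pull--back of $E$ by the projection
$\pi:U\to X$, and
$$\rho(\chi_j)\in H^2\bigl(X,(\End\,E)(-d_j)\bigr)\subset
H^2_*(\End\,E)=H^2(U,\End\,\cE).$$

\section{Skew symmetry and cohomology classes of degree 2}

In this section $U$ is any scheme, $\cE$ is a vector bundle of rank $r\geq1$ on
$U$, and $\xi\in H^2(U,\End\,\cE)$. The trace gives classes
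$$p_i=\tr(\xi^i)\in H^{2i}(U,\cO_U),\qquad i\geq1 .$$

We begin with rank two, where the argument is most transparent. The alternating
form $\cE\otimes\cE\to\wedge^2\cE$ is non--degenerate. Taking adjoints for it
gives an anti--automorphism $a\mapsto a^\dagger$ of $\End\,\cE$, which satisfies
$$a+a^\dagger=\tr(a)\id .$$
On the cohomology of even degree it induces an anti--automorphism which satisfies
the same identity. If $p_1=0$, then $\xi^\dagger=-\xi$. Hence
$(\xi^2)^\dagger=\xi^2$, and we get
$$2\xi^2=p_2\id .$$
The next proposition extends this to every rank.

\begin{prop}\label{ch}
Suppose that $r!$ is invertible on $U$ and that $p_1=\ldots=p_{r-1}=0$. Then
$$r\,\xi^r=p_r\id\qquad\mbox{in }H^{2r}(U,\End\,\cE).$$
\end{prop}

\begin{proof}
Consider the category whose objects are the vector bundles on $U$, and whose
morphisms from $A$ to $B$ form the group $\bigoplus_i\Ext^{2i}_U(A,B)$. Only even
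degrees occur, so no Koszul signs appear and the tensor product makes it a
symmetric monoidal category. Every object has a dual. Therefore endomorphisms of
tensor products have partial traces.

Let $m\geq2$, let $a_1,\ldots,a_m$ be endomorphisms of $\cE$ in this category,
and let $\sigma\in\mathfrak{S}_m$ act on $\cE^{\otimes m}$ by moving the $i$--th
factor to the place $\sigma(i)$. Denote by $\sigma'$ the permutation of
$\{2,\ldots,m\}$ obtained by deleting $1$ from its cycle. The trace of
$\sigma\circ(a_1\otimes\ldots\otimes a_m)$ over the first factor is
$$\begin{array}{ll}
\tr(a_1)\cdot\sigma'\circ(a_2\otimes\ldots\otimes a_m),&\mbox{if }\sigma(1)=1,\\[2pt]
\sigma'\circ(a_2\otimes\ldots\otimes a_1a_i\otimes\ldots\otimes a_m),&
\mbox{if }\sigma(i)=1\mbox{ and }i\neq1,
\end{array}$$
where $a_1a_i$ takes the place of $a_i$. These are the usual rules for traces in
a symmetric monoidal category (compare \cite[\S7.2]{AK}).

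Take $m=r+1$ and denote by $\Tr$ the trace over the first $r$ factors. Suppose
that the cycle of $\sigma$ containing $r+1$ has length $k+1$, and that the other
cycles have lengths $l_1,\ldots,l_s$. Applying the above rules $r$ times, we
obtain
\begin{equation}\label{cycle}
\Tr\bigl(\sigma\circ(\xi\otimes\ldots\otimes\xi\otimes\id)\bigr)
=p_{l_1}\cdots p_{l_s}\,\xi^k .
\end{equation}

The endomorphism $\sum_\sigma\sgn(\sigma)\sigma$ of $\cE^{\otimes(r+1)}$ factors
through $\wedge^{r+1}\cE=0$. So the alternating sum of the expressions
(\ref{cycle}) is zero. By hypothesis, every term having some $l_i<r$ vanishes.
Since $k+l_1+\ldots+l_s=r$, only two kinds of permutations remain. There are $r!$
cycles of length $r+1$, of sign $(-1)^r$, and each gives $\xi^r$. There are
$(r-1)!$ permutations which fix $r+1$ and are cyclic on $\{1,\ldots,r\}$, of sign
$(-1)^{r-1}$, and each gives $p_r\id$. Thus
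$$r!\,\xi^r=(r-1)!\,p_r\id ,$$
and we divide by $(r-1)!$.
\end{proof}

\section{Rank $r$ MCM modules which are free in codimension $2r+1$}

\begin{thm}\label{main}
Let $R=Q/(f_1,\ldots,f_c)$ be a local complete intersection and let $r\geq1$ be
such that $r!$ is a unit of $R$. Let $M$ be an $R$--module such that $M_\fp$ is
free of rank at most $r$ for all primes $\fp$ of height at most $2r+1$. Then $M$
is free in each of the following cases:
\begin{itemize}
\item[(i)] $M$ is MCM;
\item[(ii)] $R$ contains a field and $M$ satisfies $(S_{2r+1})$.
\end{itemize}
\end{thm}

\begin{proof}
Suppose that $M$ is not free, and localize at a minimal prime of its non--free
locus. The hypotheses are preserved. So we may assume that $M$ is not free, that
its restriction $\cE$ to $U$ is locally free, and that $\dim R\geq2r+2$. In both
cases $\depth M\geq2r+1$.

The scheme $U$ is connected because $\depth R\geq2$. Hence $\cE$ has a constant
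rank $s\leq r$. We have $s\geq1$, since a non--zero module of finite length has
depth zero.

By Lemma \ref{inj}, $H^{2i}(U,\cO_U)=0$ for $1\leq i\leq s$. Thus, for
$\xi=\rho(\chi_j)$, all the traces $p_1,\ldots,p_s$ are zero. Proposition
\ref{ch} gives
$$\rho(\chi_j^s)=\rho(\chi_j)^s=0,\qquad j=1,\ldots,c.$$
Since $2s<\depth M$, Lemma \ref{inj} shows that $\chi_j^s=0$ in
$\Ext_R^{2s}(M,M)$. By Corollary \ref{nilp}, $M$ has finite projective dimension.

In case $(i)$, $M$ is free by the Auslander--Buchsbaum formula. In case $(ii)$,
$M$ is a $(2r+1)$--th syzygy of rank $s<2r+1$, so it is free by Theorem \ref{eg}.
In both cases we have a contradiction.
\end{proof}

\begin{cor}\label{isolated}
Let $R$ be a local complete intersection which is regular in codimension $2r+1$
and in which $r!$ is a unit. Then all MCM $R$--modules of rank at most $r$ are
free. In particular, if $R$ is an isolated singularity of residue characteristic
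zero, then every non--free MCM $R$--module has rank at least $(\dim R-1)/2$.
\end{cor}

\begin{proof}
An MCM module over a regular local ring is free, so Theorem \ref{main}$(i)$
applies.
\end{proof}

\begin{cor}\label{split}
Let $X\subset\PP^N$ be a complete intersection of dimension $n\geq2r+1$, possibly
singular, over a field in which $r!\neq0$. A vector bundle $E$ of rank $r$ on $X$
splits if and only if
$$H^i_*(E)=0\qquad\mbox{for }1\leq i\leq2r-1 .$$
In particular, every ACM bundle of rank $r$ on $X$ splits.
\end{cor}

\begin{proof}
The condition is necessary because $X$ is ACM. Conversely, it says that
$M=H^0_*(E)$ has depth at least $2r+1$. The module $M_\fm$ is free of rank $r$ on
the punctured spectrum of $R_\fm$, and $\dim R_\fm\geq2r+2$. By Theorem
\ref{main}$(ii)$, $M_\fm$ is free, and so is the graded module $M$.
\end{proof}

\begin{rem}
Let $M$ have rank $r$ and Betti numbers $\beta_i$. Bruns' estimate \cite{Br} for
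the height of an ideal of minors bounds the codimension of the non--free locus of
$M$ by $2r+1+\beta_1-\beta_0$. Over a hypersurface $\beta_1\leq\beta_0$ for MCM
modules, and this gives his theorem. For $c\geq2$ this inequality between Betti
numbers fails in general. Theorem \ref{main} shows that the term
$\beta_1-\beta_0$ can nevertheless be omitted.
\end{rem}

\section{Rank $r$ ACM bundles in dimension $2r$}

In this section $K=\CC$, $X$ is a smooth complete intersection of dimension
$n=2r$, and $E$ is an ACM bundle of rank $r$ on $X$. We keep the graded notation
of Section 1 and write $h$ for the hyperplane class. Set
$$\tau_j=\tr\bigl(\rho(\chi_j)^r\bigr)\in H^n\bigl(X,\cO_X(-rd_j)\bigr),
\qquad j=1,\ldots,c.$$

\begin{lem}\label{tau}
The bundle $E$ splits if and only if $\tau_1=\ldots=\tau_c=0$.
\end{lem}

\begin{proof}
If $M=H^0_*(E)$ is free, then all the $\chi_j$ are zero. Conversely, suppose that
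all the $\tau_j$ are zero. As $\dim R=2r+1$, we have $H^{2i}(U,\cO_U)=0$ for
$0<i<r$. Proposition \ref{ch} gives $r\rho(\chi_j)^r=\tau_j\id=0$. Since
$\depth M=2r+1$, Lemma \ref{inj} yields $\chi_j^r=0$. By Corollary \ref{nilp},
the MCM module $M$ has finite projective dimension, so it is free.
\end{proof}

\begin{thm}\label{chern}
The bundle $E$ splits if and only if its Chern class $c_r(E)\in H^{2r}(X,\QQ)$ is
a multiple of $h^r$.
\end{thm}

\begin{proof}
The condition is clearly necessary. Suppose that it holds. By the Lefschetz
theorem, $c_i(E)\in\QQ h^i$ for $i<r$. Hence $\ch_r(E)\in\QQ h^r$, and the same
is true for the corresponding class in $H^r(X,\Omega^r_X)$. The pull--back of
$\cO_X(1)$ to $U$ is trivial, so $\pi^*h=0$ in $H^1(U,\Omega_U)$. Therefore
\begin{equation}\label{chzero}
\ch_r(\cE)=0\qquad\mbox{in }H^r(U,\Omega_U^r).
\end{equation}
We shall deduce that $\tau_j=0$.

The variety $U$ is smooth, and its conormal sequence
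$$0\longrightarrow\cO_U^c\xrightarrow{(df_1,\ldots,df_c)}\Omega_S\otimes\cO_U
\longrightarrow\Omega_U\longrightarrow0$$
defines morphisms $\kappa_j:\Omega_U\to\cO_U[1]$ in the derived category of $U$.
Let $\at:\cE\to\cE\otimes\Omega_U[1]$ be the Atiyah class of $\cE$. Up to sign, it
is represented on the resolution $F|_U$ by the matrices of $1$--forms $d\partial$
(see \cite{BF}). The matrices $d\tilde\partial$ lift $d\partial$ to
$\Omega_S\otimes\cO_U$. Differentiating (\ref{eis}) and reducing modulo
$(f_1,\ldots,f_c)$, we obtain
$$d\tilde\partial\cdot\partial+\partial\cdot d\tilde\partial=\sum_{j=1}^ct_j\,df_j .$$
This computes the connecting map of the conormal sequence on the Atiyah class:
$$\rho(\chi_j)=\pm(\id\otimes\kappa_j)\circ\at .$$
It follows that $\rho(\chi_j)^r=\pm(\id\otimes\kappa_j^{\otimes r})\circ\at^{(r)}$,
where $\at^{(r)}:\cE\to\cE\otimes\Omega_U^{\otimes r}[r]$ is the iterated Atiyah
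class.

The group $\mathfrak{S}_r$ acts on $\cO_U[1]^{\otimes r}$ by the sign character.
So $\kappa_j^{\otimes r}$ factors through a morphism
$\lambda_j:\Omega^r_U\to\cO_U[r]$. The image of $\tr(\at^{(r)})$ in
$H^r(U,\Omega_U^r)$ is $\pm r!\,\ch_r(\cE)$. Thus, by (\ref{chzero}),
$$\tau_j=\pm r!\,\lambda_j\bigl(\ch_r(\cE)\bigr)=0,$$
and Lemma \ref{tau} applies.
\end{proof}

We call $X$ \emph{very general} if the coefficients of $f_1,\ldots,f_c$, taken
all together, are algebraically independent over $\QQ$. This excludes a countable
union of hypersurfaces in the space of equations. The next lemma is the familiar
fact that a module over a very general $X$ follows every deformation of $X$. For
hypersurfaces this is the starting point of \cite{KRR}.

\begin{lem}\label{deform}
If $X$ is very general, then $g\chi_j=0$ for all $j$ and all forms $g$ of
degree $d_j$.
\end{lem}

\begin{proof}
We may suppose that $g$ is a monomial. By algebraic independence there is a
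derivation $\delta$ of the field $\CC$ which sends the coefficient of $g$ in
$f_j$ to $1$, and all the other coefficients of $f_1,\ldots,f_c$ to $0$. Let
$\delta$ act on $S$ through the coefficients. Then $\delta(f_j)=g$ and
$\delta(f_i)=0$ for $i\neq j$. Apply $\delta$ to (\ref{eis}) and reduce modulo
$(f_1,\ldots,f_c)$. If $s$ denotes the reduction of the matrices
$\delta(\tilde\partial)$, we get
$$s\,\partial+\partial\,s=g\,t_j .$$
So $g\,t_j$ is homotopic to zero.
\end{proof}

\begin{thm}\label{general}
Let $r\geq2$ and let $X$ be a very general complex complete intersection of
dimension $2r$, whose multidegree $(d_1,\ldots,d_c)$ is neither $(2)$ nor
$(2,2)$. Then every ACM bundle of rank at most $r$ on $X$ splits.
\end{thm}

\begin{proof}
By Corollary \ref{split} we need only consider a bundle $E$ of rank $r$. We have
$\omega_X=\cO_X(e)$ with $e=\sum_i(d_i-1)-2r-1$. By Serre duality, $\tau_j$ is a
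linear form on $R_{rd_j+e}$. By Lemma \ref{deform},
$$g\tau_j=\tr\bigl(\rho(g\chi_j)\,\rho(\chi_j)^{r-1}\bigr)=0
\qquad\mbox{for all }g\in S_{d_j}.$$
This means that $\tau_j$ vanishes on $S_{d_j}\cdot R_{(r-1)d_j+e}$. Now
$$(r-1)d_j+e=(r-1)(d_j-2)+\sum_{i=1}^c(d_i-1)-3 .$$
If $\sum_i(d_i-1)\geq3$, this number is non--negative. Otherwise the multidegree
is $(3)$, and the number is $r-2\geq0$. In both cases
$S_{d_j}\cdot R_{(r-1)d_j+e}=R_{rd_j+e}$. So all the $\tau_j$ are zero, and $E$
splits by Lemma \ref{tau}.
\end{proof}

\section{Rank 2 MCM modules and Gorenstein ideals}

We can now describe completely when rank two ACM bundles must split on smooth
complex complete intersections of dimension at least four.

\begin{thm}\label{ranktwo}
Fix a multidegree $(d_1,\ldots,d_c)$ with $c\geq 1$ and all $d_i\geq2$, and let
$X$ denote a smooth complex complete intersection of this multidegree.
\begin{itemize}
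\item[(i)] If $\dim X\geq5$, then every rank two ACM bundle on $X$ splits. This
holds over any field of characteristic different from $2$.
\item[(ii)] If $\dim X=4$, then a rank two ACM bundle $E$ on $X$ splits if and
only if $c_2(E)\in\QQ h^2$.
\item[(iii)] There exists an $X$ of dimension $4$ with a non--split rank two ACM
bundle.
\item[(iv)] A very general $X$ of dimension $4$ has such a bundle if and only if
the multidegree is $(2)$ or $(2,2)$.
\end{itemize}
\end{thm}

\begin{proof}
$(i)$ and $(ii)$ are the case $r=2$ of Corollary \ref{split} and Theorem
\ref{chern}.

$(iii)$. Here $N=c+4$. Let $g_1,g_2,g_3$ be independent linear forms and let
$u_1,u_2,u_3$ be general forms of degree $d_1-1$. As in Section 3 of
\cite{BEPP}, consider the skew symmetric matrix
$$\varphi=\left(\begin{array}{cccc}
0&g_3&-g_2&u_1\\
-g_3&0&g_1&u_2\\
g_2&-g_1&0&u_3\\
-u_1&-u_2&-u_3&0
\end{array}\right).$$
Its Pfaffian is $f_1=g_1u_1+g_2u_2+g_3u_3$. By Bertini's theorem, $V(f_1)$ is
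smooth outside $V(g_1,g_2,g_3)$. On this linear space we have
$df_1=\sum u_i\,dg_i$. So the singular locus of $V(f_1)$ is
$V(g_1,g_2,g_3,u_1,u_2,u_3)$, which has dimension $c-2$ (it is empty if $c=1$).
General forms $f_2,\ldots,f_c$ have no common zero on it, and they cut out a
smooth fourfold $X\subset V(f_1)$.

The matrix $\varphi$ and its Pfaffian adjoint form a matrix factorization of
$f_1$. Hence $\Co\varphi$ is a graded MCM module over $S/(f_1)$, and
$M=\Co\varphi\otimes_SR$ is MCM over $R$. At each point of $X$ the matrix
$\varphi$ is non--zero and has Pfaffian zero, so it has rank two. Thus $M$
defines an ACM bundle of rank two. It needs four generators, so it is not free.

$(iv)$. A smooth quadric in $\PP^5$ has rank six. The pencil of quadrics
containing a smooth intersection of two quadrics in $\PP^6$ has members of rank
six. A quadric of rank six has the form $\sum g_iu_i$ with linear $g_i,u_i$, and
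its vertex does not meet the smooth variety $X$. So the construction of $(iii)$
applies to every $X$ of multidegree $(2)$ or $(2,2)$. The other multidegrees are
covered by Theorem \ref{general}.
\end{proof}

The Bourbaki sequences of Herzog and K\"uhl \cite{HK} translate our results into
statements about ideals of codimension $2$.

\begin{cor}\label{ideals}
Let $R$ be a local complete intersection and let $I\subset R$ be an ideal of
codimension $2$ such that $R/I$ is Cohen--Macaulay of type $t$. Suppose that $R$
is regular in codimension $2t+3$ and that $(t+1)!$ is a unit. Then there is an
exact sequence
$$0\longrightarrow R^t\longrightarrow R^{t+1}\longrightarrow I\longrightarrow0 .$$
In particular, if $R$ is regular in codimension $5$ and $2$ is a unit, then every
Gorenstein ideal of codimension $2$ is generated by two elements.
\end{cor}

\begin{proof}
The module $\Ext^1_R(I,R)=\Ext^2_R(R/I,R)$ is the canonical module of $R/I$, so
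it has $t$ generators. They define an extension
\begin{equation}\label{bourbaki}
0\longrightarrow R^t\longrightarrow M\longrightarrow I\longrightarrow0
\end{equation}
with $\Ext^1_R(M,R)=0$. For $i\geq2$ we have
$\Ext^i_R(M,R)=\Ext^{i+1}_R(R/I,R)=0$. Since $R$ is Gorenstein, $M$ is MCM. It
has rank $t+1$, so it is free by Corollary \ref{isolated}.
\end{proof}

\begin{cor}\label{subschemes}
Let $X$ be a smooth complex complete intersection and let $Z\subset X$ be an
arithmetically Gorenstein subscheme of codimension $2$ in $X$. If $\dim X\geq5$,
then $Z$ is the intersection of $X$ with two hypersurfaces. If $\dim X=4$, this
holds if and only if the class of $Z$ is a multiple of $h^2$.
\end{cor}

\begin{proof}
Let $I\subset R$ be the ideal of $Z$. The graded form of (\ref{bourbaki}), with
$t=1$, gives a rank two ACM bundle $E$ with a section whose zero scheme is $Z$.
Thus $c_2(E)$ is the class of $Z$. If $E$ splits, then $I$ has two generators.
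Conversely, if $I$ has two generators, then the class of $Z$ is a multiple of
$h^2$. Now apply Theorem \ref{ranktwo}$(i)$ and $(ii)$.
\end{proof}

\begin{rems}
(i) The bound in Theorem \ref{main} is sharp for $r=1$, as the ring
$K[[x,y,z,w]]/(xy-zw)$ shows. It is sharp for $r=2$ by Theorem
\ref{ranktwo}$(iii)$.\\
(ii) In rank three we obtain the splitting on all complete intersections of
dimension at least $7$, and on the very general ones of dimension $6$ whose
multidegree is not $(2)$ or $(2,2)$. For smooth hypersurfaces dimension $5$ is
enough \cite{Tr}. We do not know whether this remains true for $c\geq2$.
\end{rems}

\end{document}
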